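\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\pf{\begin{proof}}
\def\epf{\end{proof}}
\newcommand{\ku}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\Ss}{\mathcal S}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cop}{\mathrm{cop}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Affine and noetherian PI Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

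\begin{abstract}
We show that a Hopf algebra satisfying a polynomial identity is noetherian if and only if it is finitely generated. One implication follows from a more general fact: every PI quotient algebra of a finitely generated Hopf algebra with finite Gelfand-Kirillov dimension is noetherian. It follows that every PI Hopf algebra has bijective antipode and integer or infinite Gelfand-Kirillov dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $\ku$ be an algebraically closed field of any characteristic and let $H$ be a Hopf algebra over $\ku$, with antipode $\Ss$ and augmentation ideal $H^+$. An algebra is \emph{affine} if it is finitely generated, and \emph{PI} if it satisfies a non-zero polynomial identity. It is a long-standing problem to relate three finiteness conditions on $H$: being affine, being noetherian, and having finite Gelfand-Kirillov dimension $\GK H$. See the surveys \cite{B,BGi,G}. Wu and Zhang asked whether noetherian Hopf algebras are affine \cite[\S 5]{WZ}. In the other direction, one asks whether affine Hopf algebras with finite $\GK$, and in particular affine PI Hopf algebras, are noetherian. The commutative case is classical.

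\begin{theorem}\label{th:molnar}\cite{Mo}
A commutative Hopf algebra is noetherian if and only if it is affine. \qed
\end{theorem}

Noetherian Hopf algebras are also affine when they are cocommutative \cite{Mo} or pointed \cite{JZ}; see \cite{AHV} for recent work on the pointed case. The structure theory of PI Hopf algebras has been developed mostly under both hypotheses at once \cite{BGo,WZ,BC}, and to our knowledge neither was known to imply the other. For PI algebras, affine does not imply noetherian, nor conversely. Moreover an affine PI Hopf algebra need not be finite over a commutative normal Hopf subalgebra \cite{GL}. We settle both questions for all PI Hopf algebras.

\begin{theorem}\label{th:main}
The following conditions on a PI Hopf algebra $H$ are equivalent:
\begin{enumerate}
\item\label{it:affine} $H$ is affine.
\item\label{it:noeth} $H$ is left and right noetherian.
\item\label{it:one-side} $H$ is left or right noetherian.
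\item\label{it:augm} $H^+$ is finitely generated as a left or as a right ideal.
\end{enumerate}
\end{theorem}

\pf Affine PI algebras have finite $\GK$, so \eqref{it:affine} $\Rightarrow$ \eqref{it:noeth} is a case of Theorem \ref{th:quotients} below. The implications \eqref{it:noeth} $\Rightarrow$ \eqref{it:one-side} $\Rightarrow$ \eqref{it:augm} are trivial, and \eqref{it:augm} $\Rightarrow$ \eqref{it:affine} is Proposition \ref{prop:affine}.
\epf

\begin{theorem}\label{th:quotients}
Let $H$ be an affine Hopf algebra with $\GK H<\infty$. If $I$ is an ideal of $H$ such that $H/I$ is PI, then $H/I$ is left and right noetherian.
\end{theorem}

\pf Combine Proposition \ref{prop:links} and Theorem \ref{th:criterion}. \epf

Here $I$ need not be a Hopf ideal. Whether $H$ itself is always noetherian is not decided in this paper. Both theorems extend to arbitrary base fields, see Remark \ref{rem:field}. Consequences for the antipode, flatness, $\GK$ and the Gorenstein property are collected in Corollary \ref{coro:consequences}.

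\medbreak
Our growth estimate is in the spirit of the work of Andruskiewitsch, Angiono and Heckenberger on liftings of Jordan planes \cite[\S 3]{AAH}. To exclude unwanted generators they dualize, so that the obstruction becomes a primitive element. They adjoin this element to the existing primitives and find that the growth is infinite, because one of its parameters fails a discreteness condition. We use a similar growth obstruction to exclude unwanted generators of one-sided ideals. The obstruction is now an extension of finite-dimensional modules over a larger field, that is, a matrix version of a skew-primitive element of the finite dual. We adjoin to it independent conjugates of itself, and the growth is infinite unless its parameters lie in $\ku$. A direct estimate replaces the classification results on Nichols algebras needed in \cite{AAH}. For other bounds on growth by skew-primitive elements, see \cite{WZZ}.

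Section \ref{sec:reps} contains the tools from PI theory. The growth estimate is proved in Section \ref{sec:growth}. In Section \ref{sec:noeth} we give a criterion for an affine PI algebra to be noetherian. In Section \ref{sec:affine} we show that a PI Hopf algebra is the directed union of its affine Hopf subalgebras, and we finish the proof of Theorem \ref{th:main} using a flatness theorem of Skryabin.

\subsection{Notation}
Noetherian means left and right noetherian. The letter $K$ always denotes an algebraically closed field containing $\ku$, and $V_K=K\ot_\ku V$. A \emph{representation} of an algebra $A$ over $K$ is a left $A_K$-module $X$ of finite dimension over $K$, with structure map $\rho_X:A\to\End_K X$. Tensor products and duals of representations are taken over $K$. The antipode is not assumed to be bijective.

\section{Representations over extension fields}\label{sec:reps}

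\subsection{PI algebras}
We use the following results, valid over any field. For \ref{P1}--\ref{P3} see \cite[Ch. 13]{MR}, \cite[Ch. 3 and 10]{KL}, \cite{Ro} and \cite{Br}.

\begin{enumerate}[leftmargin=*,label=\rm(P\arabic*)]
\item\label{P1} Let $A$ be prime and PI. Inverting the non-zero central elements gives a simple algebra $Q(A)$ of finite dimension over its center. Every essential one-sided ideal of $A$ contains a regular element, hence a non-zero central element.

\item\label{P2} Let $A$ be affine and PI. Then $\GK A<\infty$, and simple $A$-modules are finite-dimensional. There are finitely many minimal primes, and their intersection is nilpotent. If $A$ is also prime, then $\GK A$ is the transcendence degree of the center of $Q(A)$, and proper quotients of $A$ have strictly smaller $\GK$. In particular, affine PI algebras satisfy the ascending chain condition on primes.

\item\label{P3} (Shirshov) An affine PI algebra contains elements $w_1,\dots,w_s$, not necessarily distinct, such that the products $w_1^{m_1}\cdots w_s^{m_s}$, $m_i\in\N_0$, span it.

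\item\label{P4} \cite{J} Over an affine noetherian PI algebra, a finitely generated essential extension of a simple module has finite length, hence finite dimension. Consequently the algebra is residually finite-dimensional.

\item\label{P5} \cite{FJ} Let $R\subseteq R'$ be rings, where $R'$ is generated as an $R$-module by finitely many elements that centralize $R$. If $R'$ is noetherian, then so is $R$.
\end{enumerate}

\subsection{Integral representations}
Let $X$ be a representation of $A$ over $K$. By the \emph{eigenvalues} of $X$ we mean those of the operators $\rho_X(a)$ with $a\in A$; we stress that $a$ ranges over $A$ and not over $A_K$. Let $F(X)$ be the smallest algebraically closed subfield of $K$ containing $\ku$ and the eigenvalues of $X$. Given a $\ku$-subalgebra $C\subseteq K$, we call $X$ \emph{$C$-integral} if its eigenvalues are integral over $C$. We call $X$ \emph{constant} if it is $\ku$-integral.

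\begin{lemma}\label{lem:simple}
Let $T$ be a simple representation of $A$ over $K$ and $P=\ker\rho_T$. Then $A/P$ is prime and PI, $\rho_T$ extends to an embedding $Q(A/P)\to\End_KT$ sending the center $Z$ into $K$, and $F(T)$ is the algebraic closure of $Z$. Every ideal $P$ with $A/P$ prime and PI arises in this way.
\end{lemma}

\pf By Burnside's theorem $\rho_T(A)$ spans $\End_KT$. Hence $A/P$ is prime and PI, and its center acts by scalars. So $\rho_T$ extends to $Q(A/P)$, and $K\ot_ZQ(A/P)\simeq\End_KT$. The characteristic polynomials of the operators $\rho_T(a)$ are thus reduced characteristic polynomials, with coefficients in $Z$. Central elements are their own eigenvalues, so $F(T)=\overline Z$. Conversely, given $P$, let $K=\overline Z$ and let $T$ be the simple module of the matrix algebra $K\ot_ZQ(A/P)$.
\epf

We refer to the last $T$ as the \emph{generic representation} of $A/P$.

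\begin{lemma}\label{lem:integral}
Let $A$ be affine and $C\subseteq K$ a subalgebra.
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item $X$ is $C$-integral if and only if $C\rho_X(A)$ is a finitely generated $C$-module.
\item Subquotients of $C$-integral representations are $C$-integral. So are their tensor products if $A$ is a bialgebra, and their duals if $A$ is a Hopf algebra.
\end{enumerate}
\end{lemma}

\pf An operator is integral over $C$ if and only if its eigenvalues are. Thus (a) follows from \ref{P3} applied to $\rho_X(A)$. In (b), the claims on subquotients and duals are clear. Finally, $\rho_{X\ot Y}(A)$ lies in the image of $C\rho_X(A)\ot_CC\rho_Y(A)$, which is a module-finite $C$-algebra by (a).
\epf

If $X,Y,Z$ are representations of a Hopf algebra, then the evaluation $Y^*\ot Y\to K$ and the coevaluation $K\to Y\ot Y^*$ are morphisms. They give
\begin{align}\label{eq:adj}
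\begin{aligned}
\Hom(Z,Y\ot X)&\simeq\Hom(Y^*\ot Z,X),\\
\Hom(Z,X\ot Y^*)&\simeq\Hom(Z\ot Y,X).
\end{aligned}
\end{align}
Neither isomorphism requires $\Ss$ to be invertible.

\subsection{Trace rings}
The next lemma is a form of the standard trace ring argument, cf. \cite[\S 13.9]{MR}. We include the proof.

\begin{lemma}\label{lem:trace}
Let $A$ be affine and let $T$ be a simple representation over $K$ such that $A'=\rho_T(A)$ is noetherian. Then there is an affine subalgebra $C\subseteq K$ such that $T$ is $C$-integral and $CA'$ is generated, as an $A'$-module, by finitely many elements of $C$.
\end{lemma}

\pf Let $m=\dim_K\End_KT$. For $a\in A'$, let $L_a$ be left multiplication by $a$ on $\End_KT$. Let $w_1,\dots,w_s\in A'$ be as in \ref{P3}, and let $C$ be generated by the coefficients of the polynomials $\det(t-L_{w_i})$. Each $w_i$ is integral over $C$. So $CA'$ is a finitely generated $C$-module and $T$ is $C$-integral.

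The Capelli polynomial
\[
f(x_1,\dots,x_m;y_0,\dots,y_m)=\sum_{\sigma\in\mathbb S_m}\sgn(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(m)}y_m
\]
is multilinear and does not vanish on $\End_KT=KA'$. Hence its values on $A'$ span a non-zero ideal $I$ of $A'$. As $f$ is alternating in the $m$ variables $x_i$,
\[
f\big((t-L_a)x_1,\dots,(t-L_a)x_m;y\big)=\det(t-L_a)\,f(x_1,\dots,x_m;y).
\]
Comparing coefficients of $t$, we get $CI\subseteq I$. Since $KI=\End_KT$, there are $z_1,\dots,z_m\in I$ spanning $\End_KT$. Then $u\mapsto(uz_1,\dots,uz_m)$ embeds $CA'$ in the noetherian left $A'$-module $I^{\oplus m}$. Thus $CA'$ is finitely generated over $A'$, and the generators can be chosen in $C$.
\epf

\begin{lemma}\label{lem:enveloping}
If $A$ is semiprime, affine, noetherian and PI, then $(A\ot A^{\op})_K$ is noetherian and PI for every $K$.
\end{lemma}

\pf Let $A_1,\dots,A_r$ be the quotients of $A$ by its minimal primes. Apply Lemma \ref{lem:trace} to their generic representations, and let $\widehat A_i=C_iA_i$ be the resulting algebras. Then $(\widehat A_i\ot\widehat A_j^{\op})_K$ is a finite module over the central noetherian subring $(C_i\ot C_j)_K$, so it is noetherian and PI. By \ref{P5}, the same holds for $(A_i\ot A_j^{\op})_K$. Now $(A\ot A^{\op})_K$ is a finite subdirect product of these algebras.
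\epf

\section{Extensions and growth}\label{sec:growth}

In this section $H$ is an affine Hopf algebra. The trivial representation over $K$ is denoted by $K$.

\subsection{Adjoining skew-primitive elements}
Let $\chi:H\to K$ be an algebra map. An extension $E$ of $K$ by $\chi$ is given by a $(\chi,\varepsilon)$-derivation $\eta$, that is, by a skew-primitive element of the finite dual of $H_K$. If $\chi$ is not constant, then $\eta$ has arbitrarily many independent conjugates $\eta_1,\dots,\eta_n$ over a larger field. Their product is a matrix coefficient of $E_1\ot\dots\ot E_n$, where the $E_i$ are the conjugates of $E$. We estimate the growth of $H$ on this tensor product, for $E$ of any dimension.

\begin{prop}\label{prop:growth}
Let $E$ be a representation of $H$ over $K$ with a surjective morphism $E\to K$. If $E$ has no non-zero constant subrepresentation, then $\GK H=\infty$.
\end{prop}

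\pf Fix $n\in\N$. We show that $\GK H\ge n$.

\medbreak
\emph{Independent conjugates}. Let $L_0=\ku$. For $1\le i\le n$, let $L_i$ be an algebraic closure of the field of fractions of the domain $L_{i-1}\ot_\ku K$, and let $\sigma_i:K\to L_i$ be the natural embedding. Then $\sigma_i(K)\cap L_{i-1}=\ku$. Put $L=L_n$ and consider the representations over $L$
\begin{align*}
E_i&=L\ot_{K,\sigma_i}E,& Q_i&=E_1\ot\dots\ot E_i,& Q_0&=L.
\end{align*}
By Lemma \ref{lem:integral}, $Q_i$ is $L_i$-integral. The surjection $E\to K$ induces surjections $Q_n\to Q_{n-1}\to\dots\to Q_0$. Let $p_i:Q_n\to Q_i$ be their composites.

We claim that $Q_i$, $i\ge1$, has no non-zero $L_{i-1}$-integral subrepresentation. Consider first $E_i$. Its composition factors are the $L\ot_{K,\sigma_i}T$, with $T$ a composition factor of $E$, and $\Hom$ commutes with extension of scalars. So every simple subrepresentation of $E_i$ is isomorphic to $L\ot_{K,\sigma_i}T$ for some simple $T\subseteq E$. By hypothesis $T$ has an eigenvalue $\lambda\notin\ku$, and then $\sigma_i(\lambda)\notin L_{i-1}$. Hence $E_i$ has no non-zero $L_{i-1}$-integral subrepresentation. If now $0\ne Z\subseteq Q_{i-1}\ot E_i$ were $L_{i-1}$-integral, then \eqref{eq:adj} would give a non-zero morphism $Q_{i-1}^*\ot Z\to E_i$ with $L_{i-1}$-integral image. This proves the claim.

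\medbreak
\emph{A non-zero product}. Choose $v_0\in Q_n$ with $p_0(v_0)\ne0$. We construct recursively $h_i\in H$, $\lambda_i\in L_i\setminus L_{i-1}$, $a_i\in H_L$ and $v_i=a_iv_{i-1}$ such that $p_i(v_i)\neq0$ and $a_iQ_n$ lies in the generalized $\lambda_i$-eigenspace of $h_i$.

Since $p_{i-1}(v_{i-1})\ne0$, also $p_i(v_{i-1})\ne0$. By the claim, some $h_i\in H$ has an eigenvalue $\lambda_i\in L_i\setminus L_{i-1}$ on $H_L\,p_i(v_{i-1})$. Choose $b_i\in H_L$ such that $b_ip_i(v_{i-1})$ is a corresponding eigenvector. Choose $\pi_i\in L[h_i]$ acting on $Q_n$ as the projection onto the generalized $\lambda_i$-eigenspace. Then $\pi_i$ fixes that eigenvector, so $a_i=\pi_ib_i$ has the required properties.

In particular $a_n\cdots a_1v_0\ne0$, while $(h_i-\lambda_i)^ja_i$ kills $Q_n$ for large $j$. So there is $(j_1,\dots,j_n)\in\N_0^n$, maximal for the componentwise order, such that
\begin{align*}
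v&:=a'_n\cdots a'_1v_0\ne0,&\text{where }a'_i&=(h_i-\lambda_i)^{j_i}a_i.
\end{align*}
Expand $h_i^{m_i}$ in powers of $h_i-\lambda_i$. By maximality only the constant terms contribute, and we obtain
\begin{align}\label{eq:words}
h_n^{m_n}a'_n\cdots h_1^{m_1}a'_1v_0&=\lambda_1^{m_1}\cdots\lambda_n^{m_n}\,v,& m_1,\dots,m_n&\in\N_0.
\end{align}

\medbreak
\emph{The estimate}. Choose finite-dimensional $\ku$-subspaces $D\subseteq L$ and $V\subseteq H$ with $1,h_1,\dots,h_n\in V$ and $a'_1,\dots,a'_n\in D\ot V$. If all $m_i\le m$, then the vector \eqref{eq:words} lies in $D^nV^{n(m+1)}v_0$. The $\lambda_i$ are algebraically independent over $\ku$, because $\lambda_i\in L_i\setminus L_{i-1}$ and $L_{i-1}$ is algebraically closed. Hence the vectors \eqref{eq:words} are linearly independent over $\ku$, and
\[
(m+1)^n\le\dim_\ku D^n\cdot\dim_\ku V^{n(m+1)}\qquad\text{for all }m.
\]
Therefore $\GK H\ge n$.
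\epf

\subsection{Links between simple representations}
We say that an algebra $A$ has \emph{integral links} if the following holds for every $K$ and every subalgebra $C\subseteq K$: whenever $T,T'$ are simple representations over $K$ with $\Ext^1_{A_K}(T',T)\ne0$, then $T$ is $C$-integral if and only if $T'$ is. This property passes to quotient algebras.

\begin{prop}\label{prop:links}
If $\GK H<\infty$, then $H$ has integral links.
\end{prop}

\pf Let $0\to T\to X\to T'\to0$ be a non-split extension of simple representations over $K$. Tensor it on the right with $T'^*$ and pull back along the coevaluation $K\to T'\ot T'^*$. We get an extension
\[
0\to T\ot T'^*\to E\to K\to0.
\]
It does not split: by \eqref{eq:adj}, a splitting would give a morphism $T'\to X$ lifting the identity of $T'$. By Proposition \ref{prop:growth}, $E$ has a non-zero constant subrepresentation. Its intersection $U$ with $T\ot T'^*$ is non-zero, since otherwise it would split the extension. By \eqref{eq:adj}, $T$ is a quotient of $U\ot T'$. Thus, if $T'$ is $C$-integral, then so is $T$.

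For the converse, apply this to $H^{\op,\cop}$, which is a Hopf algebra with antipode $\Ss$. The linear duals of $T$ and $T'$ are simple representations of it with the same eigenvalues as $T$ and $T'$, and dualizing reverses the extension.
\epf

\section{Noetherianity}\label{sec:noeth}

No Hopf structure is involved in this section. The criterion below is in the spirit of the valuative criteria of Bieri and Strebel for metabelian groups \cite{BS}.

\begin{theorem}\label{th:criterion}
An affine PI algebra with integral links is noetherian.
\end{theorem}

\subsection{The radical}
We first treat the passage from prime quotients to the whole algebra. The embedding in the first step of the proof goes back to Lewin \cite{L}.

\begin{lemma}\label{lem:radical}
Let $A$ be an affine PI algebra with integral links. If all prime quotients of $A$ are noetherian, then so is $A$.
\end{lemma}

\pf Let $N$ be the intersection of the minimal primes, $\bar A=A/N$ and $M=N/N^2$. By \ref{P2}, $\bar A$ is noetherian and $N$ is nilpotent. Each $N^j/N^{j+1}$ is a quotient of the $j$-th tensor power of $M$ over $\bar A$. So it suffices to show that $M$ is finitely generated over $\bar A$ on each side. We treat the left side, the other being symmetric. We view $\bar A$-bimodules as modules over $R=\bar A\ot\bar A^{\op}$. By Lemma \ref{lem:enveloping}, $R$ and all $R_K$ are noetherian and PI.

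\medbreak
\emph{Embedding $M$ by a derivation}. Let $J$ be the kernel of the multiplication map $A\ot\bar A\to\bar A$. Then $\Omega=J/NJ$ is an $\bar A$-bimodule, and
\begin{align*}
\delta&:A\to\Omega,&\delta(a)&=a\ot1-1\ot\bar a+NJ,
\end{align*}
is a derivation. An element $\sum a_i\ot x_i$ of $J$ has class $\sum\delta(a_i)x_i$. Since $A$ is affine, it follows that $\Omega$ is a finitely generated $R$-module.

The derivation $\delta$ induces a bimodule map $M\to\Omega$, which is injective. Indeed, let $s:\bar A\to A$ be a linear section with $s(1)=1$. The left $A$-linear map $a\ot x\mapsto a\,s(x)$ sends $J$ into $N$. So it induces a map $\Omega\to M$, and this sends $\delta(y)$ to the class of $y$ for every $y\in N$. We identify $M$ with its image. In particular, $M$ is finitely generated over $R$.

\medbreak
\emph{Reduction to a prime}. As $R$ is noetherian, $M$ has a finite filtration whose factors have prime annihilators in $R$. Let $G$ be a factor, with annihilator $\fp$. It suffices to prove that $R/\fp$ is a finitely generated left $\bar A$-module.

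Let $W$ be the generic representation of $R/\fp$, defined over $K$, and let $Z_0$ be the center of $R/\fp$. Since $G$ is finitely generated and faithful over $R/\fp$, it is not $Z_0$-torsion. Hence $K\ot_{Z_0}G$ is a non-zero module over $K\ot_{Z_0}R/\fp\simeq\End_KW$. It follows that $W$ is a quotient of $G_K$. So $W\simeq M'/M''$ for some $R_K$-submodules $M''\subset M'\subseteq M_K$. Moreover $W\simeq\Hom_K(T',T)$ as a bimodule, where $T$ and $T'$ are simple representations of $\bar A$ over $K$.

\medbreak
\emph{Linking $T$ and $T'$}. Let $Y$ be the quotient of $\Omega_K/M''$ by a submodule that is maximal among those meeting $W$ trivially. Then $Y$ is a finitely generated essential extension of $W$, so $\dim_KY<\infty$ by \ref{P4}. Let $\mathfrak a$ be an ideal of finite codimension in $\bar A_K$ that kills $Y$ on both sides. Consider the algebra map to the trivial extension
\begin{align*}
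A_K&\to(\bar A_K/\mathfrak a)\ltimes Y,& a&\mapsto(\bar a,\delta(a)).
\end{align*}
Its image $B$ is a finite-dimensional quotient of $A_K$. The image of $N_K$ is the image of $M_K$ in $Y$, which contains $W$. Thus $B$ has an ideal isomorphic to $\Hom_K(T',T)$ as a bimodule. In particular $T$ and $T'$ are $B$-modules, and each central idempotent of $B$ acts on both by the same scalar. So they lie in the same block of $B$, and are joined by a chain of non-split extensions of simple $B$-modules.

\medbreak
\emph{Conclusion}. The algebra $\rho_T(\bar A)$ is noetherian, so we may choose $C\subseteq K$ for $T$ as in Lemma \ref{lem:trace}. Then $T$ is $C$-integral. Since $A$ has integral links, $T'$ is $C$-integral too. By Lemma \ref{lem:integral}, $C\rho_{T'}(\bar A)=\sum_jCu_j$ for finitely many $u_j$. Inside $\End_KW\simeq\End_KT\ot_K(\End_KT')^{\op}$ we have
\[
R/\fp\simeq\rho_W(R)\subseteq\sum_jC\rho_T(\bar A)\ot u_j.
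\]
The right-hand side is a finitely generated left $\bar A$-module by Lemma \ref{lem:trace}. As $\bar A$ is noetherian, $R/\fp$ is finitely generated as well.
\epf

\subsection{Prime quotients}
\begin{proof}[Proof of Theorem \ref{th:criterion}]
By Lemma \ref{lem:radical}, we only need to show that all prime quotients of $A$ are noetherian. Otherwise, by \ref{P2}, there is a prime $P$ maximal such that $A'=A/P$ is not noetherian. Lemma \ref{lem:radical} shows that all proper quotients of $A'$ are noetherian.

Let $I$ be a left ideal of $A'$, and choose a left ideal $I'$ such that $I\oplus I'$ is essential. By \ref{P1}, $I\oplus I'$ contains a central element $z\ne0$. Since $A'/A'z$ is noetherian, $I\oplus I'$ is finitely generated, hence so is $I$. The same argument applies to right ideals. Thus $A'$ is noetherian, a contradiction.
\end{proof}

\begin{remark}
Theorem \ref{th:quotients} fails for bialgebras. The algebra of the monoid $\langle x,y\mid xy=y\rangle$ has the basis $y^au^b$, where $u=x-1$ and $uy=0$. The elements with $a,b\ge1$ span an ideal of square zero with commutative quotient, so the algebra is PI. This ideal is not finitely generated on either side.

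Nor can finite $\GK$ be weakened to subexponential growth. Let $\mathfrak l$ be the Lie algebra with basis $x,y_0,y_1,\dots$ and brackets $[x,y_i]=y_{i+1}$, $[y_i,y_j]=0$. Then $U(\mathfrak l)$ is affine and has subexponential growth \cite{Sm}. Its quotient by all the products $y_iy_j$ is PI and is not noetherian.
\end{remark}

\section{Finite generation}\label{sec:affine}

\subsection{Affine Hopf subalgebras}
A finite-dimensional subcoalgebra $D$ of $H$ lies in the Hopf subalgebra generated by all the $\Ss^r(D)$, $r\ge0$, which is not visibly affine. For pointed Hopf algebras, the existence of enough affine Hopf subalgebras is due to Zhuang \cite{Z}. In the PI case we imitate the fact that each point of an algebraic group is a quotient of two generic points.

\begin{theorem}\label{th:locally-affine}
Let $H$ be a PI Hopf algebra and $D$ a finite-dimensional subcoalgebra. Then $D+\Ss(D)$ generates a Hopf subalgebra. Hence $H$ is the directed union of its affine Hopf subalgebras.
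\end{theorem}

\pf The coalgebra $D$ is spanned by the entries of a matrix $c\in M_n(H)$ that is multiplicative, meaning that $\Delta(c_{ij})=\sum_lc_{il}\ot c_{lj}$ and $\varepsilon(c_{ij})=\delta_{ij}$. Put $c^{(0)}=c$ and $c^{(r+1)}=\Ss(c^{(r)})^t$. These matrices are multiplicative, and
\begin{align}\label{eq:inverse}
(c^{(r+1)})^t&=(c^{(r)})^{-1}&&\text{in }M_n(H).
\end{align}
We may assume that $H$ is generated by the entries of all the $c^{(r)}$. Let $A\subseteq B$ be the subalgebras generated by $D$ and by $D+\Ss(D)$. They are affine PI subbialgebras, and $\Ss(A)\subseteq B$. By \eqref{eq:inverse}, it is enough to prove that $c^{(1)}$ is invertible in $M_n(B)$.

An element of a finite-dimensional algebra that is invertible in a larger ring is invertible in that algebra. So \eqref{eq:inverse} implies:
\begin{enumerate}[leftmargin=*,label=$(\ast)$]
\item\label{star} Let $Y$ be a representation of $H$ over $K$. Let $\Lambda\subseteq\End_KY$ be a subalgebra of finite dimension over some intermediate field of $K/\ku$. If $\Lambda$ contains the entries of $\rho_Y(c)$, or those of its inverse, then $\Lambda\supseteq\rho_Y(H)$.
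\end{enumerate}
In particular every $A_K$-submodule of such a $Y$ is an $H_K$-submodule. Below, eigenvalues and the fields $F(-)$ refer to the action of $A$. Let $d$ be the maximum of $\GK A/P$ over the primes $P$ of $A$. By \ref{P2} and Lemma \ref{lem:simple}, $d$ is the largest value of $\trdeg_\ku F(W)$ for a simple representation $W$ of $A$.

\medbreak
\emph{Step 1. If $W$ is a simple representation of $A$ with $\trdeg_\ku F(W)=d$, then $W$ extends to a representation of $H$.}

By \ref{P2}, $P=\ker\rho_W$ is a minimal prime. Let $\mathfrak P$ be an ideal of $H$ maximal subject to $\mathfrak P\cap A\subseteq P$. Since $P$ is prime, so is $\mathfrak P$. Let $Y$ be the generic representation of $H/\mathfrak P$. By \ref{star}, $Y$ is simple over $A$. So its annihilator $\mathfrak P\cap A$ in $A$ is prime, and therefore equals $P$. By Lemma \ref{lem:simple}, $Q(A/P)$ embeds in $\End Y$, with center acting by scalars. By \ref{star} it contains $\rho_Y(H)$. Thus $A\to Q(A/P)$ extends to $H$. As $\rho_W$ factors through $Q(A/P)$, the step is proved.

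\medbreak
\emph{Step 2. There is a representation $Y$ of $H$, over some $K$, such that $Y^*$ is simple over $A$ and $\trdeg_\ku F(Y^*)=d$.}

Take a simple representation $Y$ of $A$ with $\trdeg_\ku F(Y)=d$, and extend it to $H$ by Step 1. The algebra $A$ acts on $Y^*$ by the transposes of the operators in $\rho_Y(\Ss(A))$, and $\Ss(A)$ contains the entries of $c^{-1}$. By \ref{star}, $K\rho_Y(\Ss(A))=\End_KY$, so $Y^*$ is simple over $A$. Let $F=F(Y^*)$. By Lemma \ref{lem:integral}, $F\rho_Y(\Ss(A))$ has finite dimension over $F$, so it contains $\rho_Y(A)$ by \ref{star}. Hence $F(Y)\subseteq F$, as required.

\medbreak
\emph{Step 3. The matrix $c^{(1)}$ acts invertibly on $X^{\oplus n}$ for every simple $B$-module $X$.}

By \ref{P2}, $\dim X<\infty$. The image of $A$ in $\End X$ contains the entries of $c^{-1}$, so it equals the image of $B$. Thus $X$ is simple over $A$, and so is $X_K$, where $K$ and $Y$ are as in Step 2. Since $\Ss(A)\subseteq B$, the dual $X_K^*$ is a constant representation of $A$, and the evaluation $X_K^*\ot X_K\to K$ is $A$-linear.

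Let $W$ be a simple $A_K$-submodule of $X_K\ot Y^*$. The two evaluation maps give non-zero, hence surjective, morphisms of representations of $A$:
\begin{align*}
X_K^*\ot W&\to Y^*,& W\ot Y&\to X_K.
\end{align*}
The first shows, by Lemma \ref{lem:integral}, that $F(Y^*)\subseteq F(W)$. So $W$ extends to $H$ by Step 1. Then $W\ot Y$ is a representation of $H$, and by \ref{star} the kernel of the second morphism is $H$-stable. Therefore the action of $A$ on $X_K$ extends to $H$. On $B$ this extension agrees with the given action, because in both $(c^{(1)})^t$ acts as the inverse of $c$. Since $c^{(1)}$ is invertible in $M_n(H)$, it acts invertibly on $X_K^{\oplus n}$, hence on $X^{\oplus n}$.

\medbreak
The simple $M_n(B)$-modules are the $X^{\oplus n}$. By Step 3, $c^{(1)}$ lies in no maximal left ideal of $M_n(B)$. So it has a left inverse in $M_n(B)$, which must be its inverse in $M_n(H)$.
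\epf

\subsection{Flatness}
We need the following result of Skryabin.

\begin{theorem}\label{th:skryabin}\cite{S2}
Let $H$ be a residually finite-dimensional noetherian Hopf algebra. Then its antipode is bijective, and $H$ is left and right faithfully flat over every noetherian Hopf subalgebra. \qed
\end{theorem}

By Theorem \ref{th:quotients} and \ref{P4}, affine PI Hopf algebras are noetherian and residually finite-dimensional. So Theorem \ref{th:skryabin} applies to every inclusion between them.

\begin{lemma}\label{lem:flat}
A PI Hopf algebra $H$ is left and right faithfully flat over every Hopf subalgebra $B$.
\end{lemma}

\pf Consider the pairs $B'\subseteq H'$ of affine Hopf subalgebras of $B$ and of $H$. By Theorem \ref{th:locally-affine} they form a directed set, and
\[
H\ot_BM=\varinjlim H'\ot_{B'}M
\]
for every left $B$-module $M$. By Theorem \ref{th:skryabin}, each functor $H'\ot_{B'}-$ is exact and each map $M\to H'\ot_{B'}M$ is injective. Both properties pass to the limit. The other side is symmetric.
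\epf

We can now conclude as in the commutative case \cite{Mo}.

\begin{prop}\label{prop:affine}
Let $H$ be a PI Hopf algebra. If $H^+$ is finitely generated as a left or as a right ideal, then $H$ is affine.
\end{prop}

\pf Passing to $H^{\op,\cop}$ if necessary, we assume the former. By Theorem \ref{th:locally-affine} there is an affine Hopf subalgebra $B$ with $HB^+=H^+$. The map
\begin{align*}
H\ot_BH&\to(H/HB^+)\ot H,& x\ot y&\mapsto\overline{x_{(1)}}\ot x_{(2)}y,
\end{align*}
is bijective, with inverse $\bar x\ot y\mapsto x_{(1)}\ot\Ss(x_{(2)})y$. As $H/HB^+=\ku$, this map is the multiplication $H\ot_BH\to H$. Hence its section $H\ot_BB\to H\ot_BH$ is surjective, that is, $H\ot_B(H/B)=0$. By Lemma \ref{lem:flat}, $H=B$.
\epf

\subsection{Consequences}
Bijectivity of the antipode was known for affine PI Hopf algebras \cite{S1}. Faithful flatness over PI Hopf subalgebras was known for residually finite-dimensional Hopf algebras with an artinian ring of fractions \cite{S3}. For PI Hopf algebras these extra hypotheses can now be dropped.

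\begin{coro}\label{coro:consequences}
Let $H$ be a PI Hopf algebra.
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item The antipode of $H$ is bijective, and $H$ is faithfully flat over all its Hopf subalgebras.
\item $\GK H\in\N_0\cup\{\infty\}$.
\item If $H$ is affine, or noetherian on one side, then it is Artin-Schelter Gorenstein, Auslander-Gorenstein and Cohen-Macaulay.
\end{enumerate}
\end{coro}

\pf Part (a) follows from Theorems \ref{th:locally-affine} and \ref{th:skryabin} and Lemma \ref{lem:flat}. For (b), Theorem \ref{th:locally-affine} shows that $\GK H$ is the supremum of $\GK B$ over the affine Hopf subalgebras $B$. These are noetherian by Theorem \ref{th:main}, and affine noetherian PI algebras have integer $\GK$ \cite{LS}. In (c), $H$ is both affine and noetherian by Theorem \ref{th:main}, and affine noetherian PI Hopf algebras have the stated properties \cite{WZ}.
\epf

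\begin{remark}
Affine algebras with $\GK\le1$ are PI \cite{SSW}. Hence every affine Hopf algebra with $\GK\le1$, semiprime or not, is noetherian.
\end{remark}

\begin{remark}\label{rem:field}
Theorems \ref{th:main} and \ref{th:quotients} hold over an arbitrary field. Extension of scalars to the algebraic closure preserves $\GK$, the PI property, affineness and the finite generation of $H^+$. Conversely, an algebra is affine, respectively noetherian, as soon as its scalar extension is.
\end{remark}

\end{document}
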